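# Square functions and Fourier restriction for hyperbolic paraboloids

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the $L^p\to L^p$ extension estimate for the hyperbolic paraboloid in $\mathbb R^{n+1}$ with $m\le n/2$ negative principal curvatures when $p>2+\frac2n+\frac{2m}{n^2}$. The conjectured range is $p>2+\frac2n$. For every smooth compact hypersurface with nonvanishing Gaussian curvature we obtain $p>2+\frac3n$, against the Stein–Tomas exponent $2+\frac4n$. The proofs use the recent restriction theorem for the elliptic paraboloid as a black box. The main step shows that this theorem implies the reverse square function conjecture for the paraboloid, together with a sharp version of it in every signature.

## 1. Introduction

Let $n\ge2$ and $0\le m\le n/2$. For a real phase $h$ and a function $f$ supported in a ball of $\mathbb R^n$, put
$$E_hf(x,t)=\int f(\xi)e^{i(x\cdot\xi+th(\xi))}\,d\xi .$$
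The paraboloid with $m$ negative curvatures corresponds to
$$h_m(\xi)=|\xi'|^2-|\xi''|^2,\qquad \xi=(\xi',\xi'')\in\mathbb R^{n-m}\times\mathbb R^m .$$
Throughout the paper,
$$q=2+\frac2n .$$
Stein's restriction conjecture says that $E_h:L^p\to L^p(\mathbb R^{n+1})$ is bounded for all $p>q$ whenever $\det\nabla^2h\ne0$, whatever the signature.

### 1.1. Known results

The elliptic case was settled in 2026. We use the following statement.

> **(R)** For every $p>q$, $\ \|E_{h_0}f\|_{L^p(\mathbb R^{n+1})}\le C_p\|f\|_p$ for all $f$ supported in the unit ball.

This is due to OpenAI: see [O1] for $n=2$ and [O2] for all $n$, and also [O3, Ch]. These papers are recent preprints. We use only the statement (R) and nothing from their proofs.

For $m\ge1$ the following ranges were known.

* The Stein–Tomas theorem [To] gives $p\ge2+\frac4n$.
* The range $p>2+\frac4{n+1}$ is due to Bourgain and Guth [BG] for odd $n$. Barron [Ba] obtained it from bilinear estimates for all $m<n/2$. He singled out $m=n/2$ as the case where these methods do not pass Stein–Tomas.
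* Hickman and Iliopoulou [HI] proved $p>2+\frac8{3n-2m}$ for even $n$ and $p>2+\frac8{3n-2m+1}$ for odd $n$. These ranges are optimal in the larger class of Hörmander operators. Li [Li] improved the case $m=\frac n2-1$.
* Applying (R) in the variables $\xi'$ and Hausdorff–Young in $\xi''$ gives $p>2+\frac2{n-m}$.
* For $n=2$, Demeter and Wu [DW] proved $p>22/7$. See also [GLX].

For $m=n/2\ge2$, none of these results goes below $2+\frac4n$. Bourgain's Kakeya argument [Bo] does, but its local-to-global step gains only $O(n^{-2})$.

### 1.2. New results

**Theorem A.** *The operator $E_{h_m}$ is bounded from $L^p(B(0,1))$ to $L^p(\mathbb R^{n+1})$ for*
$$p>2+\frac2n+\frac{2m}{n^2}.$$

This improves the known range for every $n\ge3$ and $1\le m\le n/2$.

| $(n+1,m)$ | best range listed above | Theorem A | conjecture |
|---|---|---|---|
| $(4,1)$ | $3$ | $26/9$ | $8/3$ |
| $(5,1)$ | $8/3$ | $21/8$ | $5/2$ |
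| $(5,2)$ | $3$ | $11/4$ | $5/2$ |
| $(6,2)$ | $8/3$ | $64/25$ | $12/5$ |
| $m=n/2\ge2$ | $2+4/n$ | $2+3/n$ | $2+2/n$ |

The next theorem treats arbitrary hypersurfaces. Let $\mathcal K_\delta w(e)$ be the largest average of $|w|$ over a unit tube of radius $\delta$ and direction $e$. The Kakeya maximal estimate at exponent $\kappa$ is
$$\|\mathcal K_\delta w\|_{L^\kappa(S^n)}\le C_\varepsilon\,\delta^{1-\frac{n+1}\kappa-\varepsilon}\|w\|_{L^\kappa(\mathbb R^{n+1})}. \tag{K$_\kappa$}$$

**Theorem B.** *Let $\mathcal S\subset\mathbb R^{n+1}$ be a compact smooth hypersurface with nonvanishing Gaussian curvature. Suppose $(\mathrm K_\kappa)$ holds for some $\kappa\in[1+\frac n2,n+1]$. Then $\|\widehat{f\,d\sigma}\|_p\le C_p\|f\|_{L^p(\mathcal S)}$ for*
$$p>2+\frac2n+\frac1{\kappa-1}.$$
*In particular, the estimate holds for $p>2+\frac3n$.*

The last assertion uses $\kappa=n+1$, which follows from (R). The Katz–Tao exponent $\kappa=1+\frac{4n}7$ [KT] already gives $p>2+\frac{15}{4n}$, with no use of (R).

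Theorem A rests on a square function estimate. Let $R$ be large and $\delta=R^{-1/2}$. Call a family of $L^2$ functions $F_c$ on $\mathbb R^{n+1}$, indexed by $c\in\delta\mathbb Z^n\cap B(0,\frac52)$, *admissible for $h$* if
$$\operatorname{supp}\widehat{F_c}\subset\{(\xi,\tau):|\xi-c|\le C_0\delta,\ |\tau-h(\xi)|\le C_0\delta^2\}. \tag{1}$$
Here $C_0$ is any fixed constant, on which other constants may depend.

**Theorem C.** *If $(F_c)$ is admissible for $h_m$ and $2\le p\le q$, then*
$$\Big\|\sum_cF_c\Big\|_p\le C_\varepsilon R^{\frac m2(\frac12-\frac1p)+\varepsilon}\Big\|\Big(\sum_c|F_c|^2\Big)^{1/2}\Big\|_p .$$
*The exponent $\frac m2(\frac12-\frac1p)$ is sharp.*

For $m=0$ this is the reverse square function conjecture for the paraboloid. Its planar case is classical [Fe, Co], and the conjecture is known to imply restriction (see [Ca2]). We prove the converse implication, and we know of no earlier proof of it. For $m=n/2$ the bound goes back to Bourgain [Bo].

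Theorems A and C are deduced from (R). We do not prove the full restriction conjecture for $m\ge1$, and for $n=2$ our restriction range is weaker than that of [DW].

### 1.3. Outline

Section 3 proves Theorem C for $m=0$ by passing to the dual exponent $q'<2$. Refined decoupling controls a wave on a level set of its square function, with a loss for each tube that spends only a small part of its length in that set. Below $L^2$, the Nikodym maximal inequality shows that such tubes contribute little, and this gain outweighs the loss.

Section 4 changes the signature. We cut the hyperbolic paraboloid into strips and translate them so that they fit together along the elliptic paraboloid.

Section 5 converts a local loss $R^\gamma$ into a loss of $4\gamma/n$ in the Lebesgue exponent. It combines Bourgain's bush argument [Bo] with the two-ends induction of Wolff [Wo], in the spirit of Wang and Wu [WW]. Sorting tubes by the density of their shading, as we do in Section 3, is also an idea used in [WW].

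## 2. Tools

Fix a small $\eta>0$. We write $X\lessapprox Y$ if $X\le C_{\varepsilon,\eta}R^{\varepsilon+C\eta}Y$ for every $\varepsilon>0$, with $C$ independent of $\eta$. Since $\eta$ is arbitrary, in a statement not involving $\eta$ this means a loss of $C_\varepsilon R^\varepsilon$. A term is *negligible* if it is $O_N(R^{-N})$ for every $N$.

Fix a real $\chi\in C_c^\infty((-1,1)^n)$ with $\sum_{k\in\mathbb Z^n}\chi(\cdot-k)^2=1$, and put $\chi_c(\xi)=\chi((\xi-c)/\delta)$.

**Kakeya and Nikodym estimates.** The statement (R) implies $(\mathrm K_{n+1})$ [Bo]. This in turn implies the Nikodym maximal inequality [Ta]
$$\|\mathcal Nw\|_{n+1}\lessapprox\|w\|_{n+1},\qquad \mathcal Nw(z)=\sup_{T\ni z}\frac1{|T|}\int_T|w|. \tag{2}$$
Here $T$ ranges over all tubes of length $CR^{1+\eta}$ and radius $CR^{1/2+\eta}$, with $C$ a large constant. Note that $n+1$ is the dual exponent of $q/2$.

We also use the dual form of $(\mathrm K_\kappa)$. Let $s=\kappa/(\kappa-1)$, let $e_c$ be $\gtrsim\delta$-separated directions, and consider tubes $T$ of length $R$ and radius $R^{1/2}$ in these directions, in arbitrary positions. For $a_T\ge0$,
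$$\int\Big(\sum_Ta_T1_T\Big)^s\lessapprox\delta^{1-n(s-1)}\,\delta^{-n-2}\sum_c\Big(\sum_{T\parallel e_c}a_T\Big)^s. \tag{3}$$

**Refined decoupling** ([GIOW, Theorem 4.2], found independently by Du and Zhang, and based on [BD]). Put $p_*=2+\frac4n$. For each $c$, tile $\mathbb R^{n+1}$ by translates $T$ of
$$T_c=\{(x,t):|x+2tc|_\infty\le R^{1/2}/2,\ |t|\le R/2\}.$$
Consider a set of these tubes lying in a ball of radius $R^{1+O(\eta)}$. Suppose each $U_T$ satisfies (1) with $h=h_0$ and is negligible outside $R^\eta T$, and that the norms $\|U_T\|_{p_*}$ are comparable. If $Y$ is a union of $R^{1/2}$-cubes, each meeting at most $M$ of the tubes $R^\eta T$, then
$$\int_Y\Big|\sum_TU_T\Big|^{p_*}\lessapprox M^{2/n}\sum_T\int|U_T|^{p_*}. \tag{4}$$

**The Bochner–Riesz multiplier.** Let $P$ be the Fourier multiplier with symbol $\phi_0(\xi)\phi_1(R(\tau-|\xi|^2))$. Here $\phi_0,\phi_1$ are real bump functions, chosen so that the symbol equals $1$ on all the sets (1) for $h=h_0$. The next lemma is due to Carbery [Ca1]. We recall the proof.

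**Lemma 2.1.** *The norm of $P$ on $L^q$, and hence on $L^{q'}$, is $\lessapprox1$.*

*Proof.* Interpolating (R) with Plancherel's theorem gives
$$\|E_{h_0}f\|_{L^q(\{|t|\le\rho\})}\le C_\varepsilon\rho^\varepsilon\|f\|_q\qquad(\rho\ge1).$$
If $v$ is supported in $B(0,\rho)$, the formula for the Schrödinger kernel gives
$$|e^{it|D|^2}v(x)|=c_n\rho^n|t|^{-n/2}\Big|E_{h_0}[v(\rho\,\cdot)]\Big(\frac{\rho x}{2t},-\frac{\rho^2}{4t}\Big)\Big|.$$
For $|t|\sim\rho$ this change of variables has Jacobian comparable to $1$. Since $\frac n2-\frac nq=\frac1q$, the operator $V_t=e^{it|D|^2}\phi_0(D)$ satisfies
$$\|V_tv\|_{L^q(\{|t|\sim\rho\})}\le C_\varepsilon\rho^{1/q+\varepsilon}\|v\|_q .$$
The kernel of $V_t$ decays rapidly for $|x|\ge C\rho$, so the support condition on $v$ can be dropped. Summing over dyadic scales gives the same bound on $\{|t|\le\rho\}$. Finally,
$$PG(\cdot,t)=\int R^{-1}\check\phi_1\Big(\frac{t-t'}R\Big)V_{t-t'}G(\cdot,t')\,dt' .$$
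Split $G$ into time intervals of length $R$ and apply Minkowski's and Hölder's inequalities in $t'$. The pieces sum because $\check\phi_1$ decays rapidly. ∎

## 3. Restriction implies the reverse square function estimate

For a function $G$ on $\mathbb R^{n+1}$, put
$$U=PG,\qquad U_c=\chi_c^2(D_x)U\quad(c\in\delta\mathbb Z^n),\qquad SG=\Big(\sum_c|U_c|^2\Big)^{1/2}.$$

**Proposition 3.1.** $\ \|SG\|_{q'}\lessapprox\|G\|_{q'}$.

*Proof of Theorem C for $m=0$.* Plancherel's theorem gives $\|SG\|_2\lesssim\|G\|_2$. By interpolation, $\|SG\|_{p'}\lessapprox\|G\|_{p'}$ for $2\le p\le q$. If $(F_c)$ is admissible for $h_0$, then
$$\langle F_c,G\rangle=\langle F_c,U\rangle=\sum_{|\tilde c-c|\lesssim\delta}\langle F_c,U_{\tilde c}\rangle .$$
Hence $|\langle\sum_cF_c,G\rangle|\lesssim\int(\sum_c|F_c|^2)^{1/2}\,SG$. Hölder's inequality and duality finish the proof. ∎

*Proof of Proposition 3.1.* Put
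$$r=\frac{q'}2=\frac{n+1}{n+2}\in\Big(\frac12,1\Big).$$
The kernel of $G\mapsto U_c$ is $O_N\big(|T_c|^{-1}(1+\delta|x+2tc|+|t|/R)^{-N}\big)$. So it suffices to treat $G$ supported in a cube of side $R$, with $\|G\|_{q'}=1$. Then $U$ and $U_c$ are $O(1)$, and they decay rapidly at distances greater than $R^{1+\eta}$ from that cube. Let
$$\Sigma=\int(SG)^{q'} .$$
We may assume $\Sigma\ge1$. By Lemma 2.1, it suffices to prove
$$\Sigma\lessapprox\|U\|_{q'}^{q'}. \tag{5}$$

**Step 1: wave packets.** Choose a Schwartz function $\psi$ with compact Fourier support and $\sum_{k\in\mathbb Z^{n+1}}\psi(\cdot-k)=1$. Its affine images form a partition of unity $(\psi_T)$ adapted to the tiling by translates of $T_c$. Put
$$U_T=\psi_TU_c,\qquad a_T=\|U_T\|_\infty^2 .$$
Then $U=\sum_TU_T$. Each $U_T$ satisfies (1) with a larger constant, and it is negligible outside $R^\eta T$.

Let $\mathbb T$ be the set of tubes with $a_T\ge R^{-A}$, where $A=A(n)$ is large. These tubes lie in a ball of radius $R^{1+O(\eta)}$. The remaining packets satisfy
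$$\Big\|\sum_{T\notin\mathbb T}|U_T|\Big\|_{L^1\cap L^\infty}\le R^{C(n)-A/2}. \tag{6}$$

Tile $\mathbb R^{n+1}$ by cubes $B$ of side $R^{1/2+\eta}$. Let $T^*$ be the union of those $B$ for which $3B$ meets $R^\eta T$. Thus $R^\eta T\subset T^*\subset CR^\eta T$. Define
$$g=\sum_{T\in\mathbb T}a_T1_{T^*}.$$
This function is constant on each $B$. We claim that
$$\int g^r\lessapprox\Sigma. \tag{7}$$

Let $\mathcal A_c$ be convolution with the normalized indicator function of $2CR^\eta T_c$. For $w\ge0$,
$$\int\sum_c|\mathcal A_cv_c|^2\,w\lesssim\int\sum_c|v_c|^2\,\mathcal Nw .$$
By (2), the map $(v_c)\mapsto(\mathcal A_cv_c)$ has norm $\lessapprox1$ on $L^q(\ell^2)$. It is self-adjoint, so the same holds on $L^{q'}(\ell^2)$.

Bernstein's inequality gives $a_T^{1/2}\lesssim|T|^{-1}\|U_T\|_1$. For $T\in\mathbb T$ the negligible tail of $U_T$ can be absorbed, so $a_T^{1/2}\lessapprox\mathcal A_c|U_c|$ on $T^*$. For fixed $c$, the sets $T^*$ overlap $\lessapprox1$ times. Therefore $g\lessapprox\sum_c(\mathcal A_c|U_c|)^2$, and (7) follows.

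**Step 2: a level set.** By (6), the set $\{g=0\}$ contributes at most $\frac12$ to $\Sigma$. Hölder's inequality gives
$$\frac\Sigma2\le\Big(\int_{g>0}(SG)^2g^{r-1}\Big)^r\Big(\int g^r\Big)^{1-r}.$$
Together with (7), this yields $\Sigma\lessapprox\int_{g>0}(SG)^2g^{r-1}$.

The nonzero values of $g$ lie in $[R^{-A},R^C]$. Hence there is $\beta\ge R^{-A}$ such that the set $Y=\{\beta\le g<2\beta\}$ satisfies
$$Z:=\beta^{1-r}\Sigma\lessapprox\int_Y(SG)^2 .$$

Put $Y^+=\bigcup_{B\subset Y}3B$. On a cube $B$ we have $U_c=\chi_c^2(D_x)(1_{3B}U)$ up to a negligible error. By Plancherel's theorem, $\int_B(SG)^2\lesssim\int_{3B}|U|^2$ up to a negligible error. Since $Z\ge R^{-A}$, summing over $B\subset Y$ gives
$$Z\lessapprox\int_{Y^+}|U|^2. \tag{8}$$

**Step 3: tubes that rarely visit $Y$ contribute little.** For dyadic $\lambda\le1$, let $\mathbb T_\lambda$ consist of the $T\in\mathbb T$ with $\lambda|T^*|\le|T^*\cap Y|<2\lambda|T^*|$. Only $O(\log R)$ of these sets are nonempty. Put
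$$g_\lambda=\sum_{T\in\mathbb T_\lambda}a_T1_{T^*},\qquad I_\lambda=\int_Yg_\lambda .$$
Then $\int g_\lambda\sim I_\lambda/\lambda$. We claim that
$$I_\lambda\lessapprox\lambda^rZ. \tag{9}$$

For $w\ge0$ and $T\in\mathbb T_\lambda$,
$$\int_{T^*}w\lesssim|T^*|\inf_{T^*}\mathcal Nw\le\lambda^{-1}\int_{T^*\cap Y}\mathcal Nw .$$
Multiply by $a_T$ and sum. By (2) and duality, $\|g_\lambda\|_{q/2}\lessapprox\lambda^{-1}\|1_Yg_\lambda\|_{q/2}$. Since $q/2=1+\frac1n$ and $g_\lambda\le2\beta$ on $Y$, this gives
$$\int g_\lambda^{1+1/n}\lessapprox\Big(\frac\beta\lambda\Big)^{1/n}\int g_\lambda .$$

In other words, $g_\lambda^{1/n}$ has mean $\lessapprox(\beta/\lambda)^{1/n}$ for the probability measure proportional to $g_\lambda\,dz$. Apply Jensen's inequality for this measure to the convex decreasing function $y\mapsto y^{-n(1-r)}$. We obtain
$$\int g_\lambda^r\gtrapprox\Big(\frac\beta\lambda\Big)^{r-1}\int g_\lambda\sim\beta^{r-1}\lambda^{-r}I_\lambda .$$
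The left side is $\lessapprox\Sigma$ by (7). This proves (9).

**Step 4: decoupling.** Let $U^\lambda=\sum_{T\in\mathbb T_\lambda}U_T$. On $3B$, only the packets with $B\subset T^*$ are non-negligible, and there are $\lessapprox1$ of them for each $c$. Multiply their sum by a cutoff adapted to $3B$ with Fourier support in $B(0,\delta)$. Plancherel's theorem then gives $\int_{3B}|U^\lambda|^2\lessapprox\int_Bg_\lambda$, up to a negligible error. Thus
$$\int_{Y^+}|U^\lambda|^2\lessapprox I_\lambda. \tag{10}$$

Split $\mathbb T_\lambda$ into $O(\log^2R)$ classes, in each of which $a_T\sim a$ and the norms $\|U_T\|_{p_*}$ are comparable. For $B\subset Y$, the cube $3B$ meets $O(\beta/a)$ tubes $R^\eta T$ from one class, because $g<2\beta$ on $B$. Also $\int|U_T|^{p_*}\lessapprox a^{1+2/n}|T|$. Applying (4) to each class gives
$$\int_{Y^+}|U^\lambda|^{p_*}\lessapprox\beta^{2/n}\sum_{T\in\mathbb T_\lambda}a_T|T|\lesssim\beta^{2/n}\frac{I_\lambda}\lambda. \tag{11}$$

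Now $q=(2+p_*)/2$. By Cauchy–Schwarz, (10), (11) and then (9),
$$\int_{Y^+}|U^\lambda|^q\lessapprox\beta^{1/n}\lambda^{-1/2}I_\lambda\lessapprox\lambda^{r-1/2}\beta^{1/n}Z\le\beta^{1/n}Z .$$

Packets with $|T^*\cap Y|=0$ are negligible on $Y^+$. The packets in (6) contribute at most $R^{C-Aq/2}$ to the $q$-th power of the norm. For large $A$ this is less than $\beta^{1/n}Z$, since $\beta^{1/n}Z\ge R^{Ar-Aq/2}$. Summing over $\lambda$, we get
$$\int_{Y^+}|U|^q\lessapprox\beta^{1/n}Z. \tag{12}$$

**Step 5: conclusion.** By (8), Hölder's inequality and (12),
$$Z\lessapprox\|U\|_{q'}\,(\beta^{1/n}Z)^{1/q}.$$
Hence $Z\lessapprox\beta^{q'/(nq)}\|U\|_{q'}^{q'}$. Since $\frac{q'}{nq}=\frac1{n+2}=1-r$ and $Z=\beta^{1-r}\Sigma$, this is (5). ∎

## 4. Changing the signature

*Proof of Theorem C for $m\ge1$.* Write $c=(c',b)$ with $b\in\delta\mathbb Z^m$, and put $G_b=\sum_{c'}F_{(c',b)}$. We first show that
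$$\Big\|\sum_bG_b\Big\|_p\lesssim\delta^{-m(\frac12-\frac1p)}\Big\|\Big(\sum_b|G_b|^2\Big)^{1/2}\Big\|_p. \tag{13}$$

Let $\Pi_b$ be the multiplier $\phi((\xi''-b)/\delta)$, where $\phi$ is a bump function equal to $1$ on $B(0,C_0)$. Then $\Pi_bG_b=G_b$. Consider the map $(v_b)\mapsto\sum_b\Pi_bv_b$.

By Plancherel's theorem it has norm $O(1)$ from $L^2(\ell^2)$ to $L^2$. There are $O(\delta^{-m})$ indices $b$, and the kernels of the $\Pi_b$ all have the same absolute value, with integral $O(1)$. So the map has norm $O(\delta^{-m/2})$ from $L^\infty(\ell^2)$ to $L^\infty$. Interpolation gives (13).

Next, translate each strip in frequency. Put
$$\widetilde F_{(c',-b)}(x,t)=e^{i(2|b|^2t-2b\cdot x'')}F_{(c',b)}(x,t).$$
A frequency of $F_{(c',b)}$ has the form $(\xi',b+\zeta,\tau)$, where $|\zeta|\lesssim\delta$ and
$$\tau=|\xi'|^2-|b|^2-2b\cdot\zeta+O(\delta^2).$$
The modulation moves it to $(\xi',-b+\zeta,\tau+2|b|^2)$, and
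$$\tau+2|b|^2=|\xi'|^2+|-b+\zeta|^2+O(\delta^2).$$
Thus $(\widetilde F_c)$ is admissible for the *elliptic* phase $h_0$, with a larger constant $C_0$.

The modulation depends only on $b$. So $\widetilde G_b=\sum_{c'}\widetilde F_{(c',-b)}$ has the same absolute value as $G_b$. Let $\epsilon_b$ be independent random signs. Khintchine's inequality and the case $m=0$ give
$$\Big\|\Big(\sum_b|G_b|^2\Big)^{1/2}\Big\|_p^p\lesssim\mathbb E\Big\|\sum_b\epsilon_b\widetilde G_b\Big\|_p^p\lessapprox\Big\|\Big(\sum_c|F_c|^2\Big)^{1/2}\Big\|_p^p .$$
Combining this with (13) proves the inequality.

For sharpness, use only the points $c=(b,0,b)\in\mathbb R^m\times\mathbb R^{n-2m}\times\mathbb R^m$ with $b\in\delta\mathbb Z^m$ and $|b|\le1$. At these points $h_m(c)=0$. Take $F_c=e^{ic\cdot x}\psi(x/R,t/R)$, where $\psi$ is Schwartz, $\psi(0)\neq0$, and $\widehat\psi$ is supported near the origin.

The square function has $L^p$ norm comparable to $\delta^{-m/2}R^{(n+1)/p}$. The periodic function $|\sum_ce^{ic\cdot x}|$ is $\gtrsim\delta^{-m}$ on a set of density $\gtrsim\delta^m$. Hence $\|\sum_cF_c\|_p\gtrsim\delta^{-m+m/p}R^{(n+1)/p}$, and the ratio of the two norms is $\gtrsim\delta^{-m(1/2-1/p)}$. ∎

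## 5. Removing a power loss

In this section $h$ is any smooth phase on $\overline{B(0,3)}$ satisfying
$$|\nabla h(\xi)-\nabla h(\tilde\xi)|\sim|\xi-\tilde\xi|, \tag{14}$$
and $E=E_h$. For $f$ supported in $B(0,2)$ and $p\ge2$, define
$$\|f\|_{p,R}^p=\delta^n\sum_{c\in\delta\mathbb Z^n}\Big(\delta^{-n}\int_{c+[-\delta,\delta]^n}|f|^2\Big)^{p/2}.$$
Unlike the $L^p$ norm, this norm is stable under selecting wave packets. For $2\le p_0\le p$ and $1\le R'\le R$, Hölder's inequality gives
$$\|f\|_2\lesssim\|f\|_{p_0,R}\lesssim\|f\|_{p,R}\lesssim\|f\|_p,\qquad \|f\|_{p,R'}\lesssim\|f\|_{p,R}, \tag{15}$$
with constants independent of $R$ and $R'$.

Expand $\chi_cf$ in a Fourier series on $c+[-\pi\delta,\pi\delta]^n$, multiply by $\chi_c$, and sum over $c$. This gives
$$f=\sum_Tf_T,\qquad f_T=b_T\chi_c(\xi)e^{-iy\cdot\xi},\qquad T=(c,y)\in\delta\mathbb Z^n\times\delta^{-1}\mathbb Z^n .$$
For a set $\mathbb W$ of indices, write $f_{\mathbb W}=\sum_{T\in\mathbb W}f_T$. By Parseval's identity,
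$$\|f_{\mathbb W}\|_{p,R}^p\lesssim\delta^n\sum_c\Big(\sum_{y:(c,y)\in\mathbb W}|b_{(c,y)}|^2\Big)^{p/2}\lesssim\|f\|_{p,R}^p. \tag{16}$$
Since $p\ge2$, it follows that if each index lies in $O(1)$ of the sets $\mathbb W_j$, then
$$\sum_j\|f_{\mathbb W_j}\|_{p,R}^p\lesssim\|f\|_{p,R}^p. \tag{17}$$

Fix a Schwartz function $\varphi$ on $\mathbb R$ with compact Fourier support and $|\varphi|\ge1$ on $[0,1]$. Integration by parts gives
$$|\varphi(t/R)Ef_T(x,t)|\le C_N\delta^n|b_T|\big(1+|t|/R+\delta|x+t\nabla h(c)-y|\big)^{-N}. \tag{18}$$

**Proposition 5.1.** *Let $p_0\ge2$ and $\gamma\ge0$. Suppose that*
$$\int_{[0,R]^{n+1}}|Ef|^{p_0}\lessapprox R^\gamma\|f\|_{p_0,R}^{p_0} \tag{19}$$
*for all large $R$ and all $f$ supported in $B(0,2)$. Put $p=p_0+\frac{4\gamma}n$. Then for $f$ supported in $B(0,1)$,*
$$\|Ef\|_{L^p([0,R]^{n+1})}\le C_\varepsilon R^\varepsilon\|f\|_p .$$

*Proof.* For $R\ge1$, let $\mathbf A(R)$ be the best constant in
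$$\int_Q|Ef|^p\le\mathbf A(R)\|f\|_{p,R}^p,\qquad \operatorname{supp}f\subset B(0,1+R^{-1/4}),$$
where $Q$ is a cube of side $R$. Modulating $f$ shows that the position of $Q$ does not matter. By (15), $\mathbf A(R)\lesssim R^{n+1}$.

Fix an integer $K\ge16$ and let $R$ be large in terms of $K$. In this proof the constants in $\lessapprox$ may depend on $K$. Take $Q=[0,R]^{n+1}$ and $\|f\|_{p,R}=1$, so that $\sum_T|b_T|^2\lesssim\delta^{-n}$. Put
$$T^*=\{(x,t)\in Q:|x+t\nabla h(c)-y|\le R^{1/2+\eta}\}.$$
By (18), the indices with $T^*=\emptyset$ or $|b_T|\le R^{-10n}$ contribute $O(1)$ to $\|Ef\|_{L^p(Q)}$. Discard them. Divide the remaining indices into $O(\log R)$ classes according to the dyadic size of $|b_T|$.

**Selecting bushes.** Consider a class with $W$ tubes. If some point of $Q$ lies in more than $W^{1/2}$ of its tubes $T^*$, remove these tubes and call them a *bush* centered at that point. Repeat with the remaining tubes for as long as possible. This produces at most $W^{1/2}$ disjoint bushes, and every point of $Q$ lies in at most $W^{1/2}$ of the leftover tubes.

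Do this for every class. Split $Q$ into cubes $Q_j$ of side $R/K$. Let $\mathbb W_j$ be the union of all bushes, from all classes, whose centers lie in $3Q_j$. Let $\mathbb W_j'$ be the set of all other retained indices.

**The near part.** Each index lies in $O(1)$ of the sets $\mathbb W_j$. The function $f_{\mathbb W_j}$ is supported in
$$B(0,1+R^{-1/4}+2\sqrt n\,\delta)\subset B(0,1+(R/K)^{-1/4}).$$
By (15) and (17),
$$\sum_j\int_{Q_j}|Ef_{\mathbb W_j}|^p\le C\,\mathbf A(R/K), \tag{20}$$
with $C$ independent of $K$.

**The far part.** Suppose two points at distance at least $R/K$ lie in a common tube $T^*$. Their times then differ by $\gtrsim R/K$, so they determine $\nabla h(c)$ up to an error $O(KR^\eta\delta)$. By (14) there are $\lessapprox1$ possible values of $c$, and for each of them there are $\lessapprox1$ possible values of $y$. So the two points lie in $\lessapprox1$ common tubes.

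Fix $z\in Q_j$ and a class with $W$ tubes and $|b_T|\sim b$. Each bush centered outside $3Q_j$ has $\lessapprox1$ tubes through $z$. Counting the leftover tubes as well, the class has $\lessapprox W^{1/2}$ tubes of $\mathbb W_j'$ through $z$. Moreover,
$$bW^{1/2}\lesssim\Big(\sum_T|b_T|^2\Big)^{1/2}\lesssim\delta^{-n/2}.$$
Summing (18) over the classes, we obtain
$$\|Ef_{\mathbb W_j'}\|_{L^\infty(Q_j)}\lessapprox\delta^{n/2}=R^{-n/4}.$$
By (15) and (16), $\|f_{\mathbb W_j'}\|_{p_0,R}\lesssim1$. So (19) gives
$$\int_{Q_j}|Ef_{\mathbb W_j'}|^p\lessapprox R^{-\frac n4(p-p_0)}R^\gamma=1. \tag{21}$$

**Closing the induction.** Add (20) and the $K^{n+1}$ bounds (21), with $\eta$ small in terms of $\varepsilon$. For large $R$ this gives
$$\mathbf A(R)\le C_1\mathbf A(R/K)+C_{K,\varepsilon}R^\varepsilon,$$
where $C_1$ is independent of $K$ and $\varepsilon$. Choose $K$ with $K^\varepsilon\ge2C_1$ and iterate. This yields $\mathbf A(R)\le C_\varepsilon R^\varepsilon$, and (15) finishes the proof. ∎

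## 6. Proofs of the restriction theorems

Let $h$ satisfy (14), and let $f$ be supported in $B(0,2)$. The functions
$$F_c=\varphi(t/R)E(\chi_c^2f)$$
are admissible for $h$, and $|Ef|\le|\sum_cF_c|$ on $[0,R]^{n+1}$.

By (18) and Cauchy–Schwarz,
$$|F_c|^2\le C_N\delta^{2n}\sum_y|b_{(c,y)}|^2\big(1+|t|/R+\delta|x+t\nabla h(c)-y|\big)^{-N}.$$
Each weight on the right is dominated by a sum of indicator functions of tubes in the direction $(-\nabla h(c),1)$, with coefficients of total size $O(1)$. These directions are $\gtrsim\delta$-separated by (14).

Assume $(\mathrm K_\kappa)$ and put $s=\kappa/(\kappa-1)$. Then (3) and (16) give
$$\int\Big(\sum_c|F_c|^2\Big)^s\lessapprox\delta^{2ns}\,\delta^{1-n(s-1)}\,\delta^{-n-2}\,\delta^{-n}\|f\|_{2s,R}^{2s}=R^{\frac12-\frac{n(s-1)}2}\|f\|_{2s,R}^{2s}. \tag{22}$$

We finish both proofs with Tao's $\varepsilon$-removal lemma [Ta], which holds for every hypersurface with nonvanishing Gaussian curvature (see also [Ki]). It states that an $L^p\to L^p$ extension bound on cubes of side $R$, with constant $C_\varepsilon R^\varepsilon$ for every $\varepsilon>0$, implies the global $L^{\tilde p}\to L^{\tilde p}$ bound for every $\tilde p>p$.

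*Proof of Theorem A.* Take $h=h_m$ and $\kappa=n+1$. Then $2s=q$, and the power of $R$ in (22) vanishes. Theorem C therefore gives (19) with
$$p_0=q,\qquad\gamma=\frac m2\Big(\frac q2-1\Big)=\frac m{2n}.$$
Proposition 5.1 applies with $p=q+\frac{2m}{n^2}$, and $\varepsilon$-removal completes the proof. ∎

*Proof of Theorem B.* After a partition of unity and affine changes of variables, we may assume that $\mathcal S$ is the graph of a phase satisfying (14). The hypothesis on $\kappa$ ensures that $2\le2s\le p_*=2+\frac4n$.

In place of Theorem C we use Bourgain's inequality [Bo], valid for all admissible families:
$$\int\Big|\sum_cF_c\Big|^{2s}\lesssim R^{\frac{n(s-1)}4}\int\Big(\sum_c|F_c|^2\Big)^s. \tag{23}$$

To recall its proof, put $F=\sum_cF_c$ and tile space by cubes $B$ of side $\delta^{-1}$. Let $\psi_B$ be a Schwartz cutoff adapted to $B$, with $|\psi_B|\ge1$ on $B$ and Fourier support in $B(0,C\delta)$. Then $\psi_BF$ has Fourier support within $O(\delta)$ of $\mathcal S$. The Stein–Tomas theorem gives $\|\psi_BF\|_{p_*}\lesssim\delta^{1/2}\|\psi_BF\|_2$, so by Hölder's inequality
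$$\|\psi_BF\|_{2s}^{2s}\lesssim\delta^{\frac{(n+2)(s-1)}2}\|\psi_BF\|_2^{2s}.$$
By Plancherel's theorem and Hölder's inequality,
$$\|\psi_BF\|_2^{2s}\lesssim\Big(\int|\psi_B|^2\sum_c|F_c|^2\Big)^s\lesssim\delta^{-(n+1)(s-1)}\int|\psi_B|^2\Big(\sum_c|F_c|^2\Big)^s .$$
Summing over $B$ proves (23).

Together, (22) and (23) give (19) with $p_0=2s$ and $\gamma=\frac12-\frac{n(s-1)}4\ge0$. Proposition 5.1 applies with
$$p=2s+\frac2n-(s-1)=2+\frac2n+\frac1{\kappa-1},$$
and $\varepsilon$-removal completes the proof. ∎
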